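\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title{\textbf{\Large{An asymptotic existence result on mutually unbiased bases}}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We prove that for every integer $k$ there are $k$ mutually unbiased bases of $\C^d$ in all
sufficiently large dimensions $d$. So the maximum number of such bases tends to infinity with
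$d$, which answers a question of Klappenecker and R\"otteler. The best lower bound previously
available in all large dimensions was three. We substitute real Hadamard matrices into
transversal designs to obtain orthogonal matrices whose products have constant modulus on
prescribed sets of positions. These are assembled over segments of unequal sizes, and the
resulting inner products are corrected exactly by adding terms at right angles in the complex plane.
\end{abstract}

\section{Introduction}

Two quantum measurements are complementary when certainty about the outcome of one forces the
outcome of the other to be uniformly random. Families of such measurements are used in state
tomography and in cryptography, and the same objects serve as incoherent dictionaries in
compressed sensing. We refer to \cite{McNultyWeigert} for a survey.

\begin{definition}
Orthonormal bases of $\C^d$ are {\em mutually unbiased} if $|\langle x,y\rangle|^2=1/d$
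whenever $x$ and $y$ belong to different bases. We write $N(d)$ for the largest number of
mutually unbiased bases (MUBs) of $\C^d$, where $d\geq 2$.
\end{definition}

\subsection{Lower bounds and the analogy with Latin squares}

One has $N(d)\leq d+1$, with equality when $d$ is a prime power \cite{Ivanovic,WoottersFields}.
Tensor products then give
\begin{equation}\label{product}
N(d)\geq 1+\min\{p_1^{a_1},\ldots,p_m^{a_m}\},
\end{equation}
where $d=p_1^{a_1}\cdots p_m^{a_m}$ is the prime factorisation \cite{KR,Zauner}. For
$d\equiv 2\bmod 4$ this says only that $N(d)\geq 3$. Zauner conjectured that $N(6)=3$, and a
recent computer-assisted proof shows that the bound $d+1$ is not attained in that dimension
\cite{OpenAI}.

Inequality \eqref{product} is the counterpart of MacNeish's bound for mutually orthogonal Latin
squares. That bound was overcome with pairwise balanced designs \cite{BSP}, after which Chowla,
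Erd\H{o}s and Straus proved that the number of squares tends to infinity with the order
\cite{CES}. Klappenecker and R\"otteler asked whether likewise $N(d)\to\infty$ \cite{KR}. Wocjan
and Beth used Latin squares to prove this for square $d$ \cite{WocjanBeth}. However, any tensor
factorisation of a dimension $d\equiv2\bmod4$ has a factor in the same congruence class, and we
know of no earlier proof even that $N(d)\geq4$ for all large $d$. In Theorem \ref{main} we show
that $N(d)\to\infty$.

Our starting point is the substitution of rows of Hadamard matrices into the incidence matrix of
a design, which is due to Goethals and Seidel \cite{GoethalsSeidel} and to Fickus, Mixon and
Tremain \cite{FMT}. Bryant and \'O Cath\'ain \cite{BOC} observed that by allowing Hadamard
matrices of different orders at different points one reaches all large dimensions, at the price
of inner products which are only of the right order of magnitude. We too allow pieces of unequal
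sizes, but we then remove the error. Every inner product is first made too small, and a second
term is added to it at right angles. Section \ref{partial} provides the tools for doing this,
and Section \ref{existence} applies them. Every Hadamard matrix in these sections is real and has
first row $(1,\ldots,1)$. A {\em Hadamard order} is the order of such a matrix.

\section{Partial systems of unbiased bases}\label{partial}

Fix $k\geq2$. We build all $k$ bases at once, a few columns at a time.

\begin{definition}
A {\em partial system} is a list of complex matrices $\Phi_1,\ldots,\Phi_k$ of equal size, each
having orthonormal columns and $d$ rows. The row indices are called {\em points}. For $i\neq j$
put $P_{ij}=\Phi_i\Phi_j^*$. The {\em load} of an entry $z$ of $P_{ij}$ is $d|z|^2$. A set of
positions is {\em full} if all of its entries have load $1$, and its {\em deficit} is the sum of
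$1/d-|z|^2$ over its entries. The {\em unused space} of basis $i$ is the orthogonal complement
of the column space of $\Phi_i$.
\end{definition}

If the $\Phi_i$ are square and every $P_{ij}$ is full, then the rows of the $\Phi_i$ form $k$
MUBs. Since $P_{ij}P_{ij}^*=\Phi_i\Phi_i^*$, we have the following conservation law.

\begin{lemma}\label{conservation}
Suppose that the unused space of basis $i$ is the sum of a space of dimension $m$ supported on a
set $\sigma$ of points and a space vanishing on $\sigma$. Then for each $j\neq i$ the rows of
$P_{ij}$ indexed by $\sigma$ have total deficit $m$. \qed
\end{lemma}

Put $q=4^k$, $q'=144^k$ and $K=q^2$. Let $M\geq 2^{K+1}$ be a power of $q$, and put
$f=\binom k2M^2$. A matrix is {\em flat} if all of its entries have the same modulus.

\begin{lemma}[cf.\ \cite{WocjanBeth}]\label{nets}
If $m$ is a power of $q$ or of $q'$, then there are real orthogonal matrices $B_1,\ldots,B_k$ of
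order $m$ such that all $B_i$ and all $B_iB_j^\top$ with $i\neq j$ are flat.
\end{lemma}

\begin{proof}
By taking tensor powers we may assume that $m=h^2$, where $h$ is the order of the ring
$\F_{2^k}$ or $\F_{4^k}\times\F_{3^k}$. Then $h$ is a Hadamard order, and the ring has elements
$a_0,\ldots,a_k$ with invertible differences. On each line $y=a_ix+c$ place the rows of a
Hadamard matrix divided by $\sqrt h$. For fixed $i$ these are the rows of an orthogonal matrix
$O_i$. Lines of different slopes meet exactly once, so $O_iO_j^\top$ is flat for $i\neq j$. Take
$B_i=O_iO_0^\top$.
\end{proof}

For an integer $b\geq0$, to be chosen later, let
\[ X_\ell=\F_M\times\F_M\times\{1,\ldots,q'^{\,b}\}\times\Z_q^{\ell},\qquad n_\ell=|X_\ell|. \]
We call the first coordinate the {\em part}, and the last $\ell$ coordinates the {\em digits}.
Distribute the digit positions $1,2,3,\ldots$ cyclically among the $f$ quadruples $(i,j,x,x')$
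with $1\leq i<j\leq k$ and $x,x'\in\F_M$.

A {\em word} is a string $t=t_1\cdots t_c$ over $\Z_q$, possibly empty. Let $i<j$ and
$fc\leq\ell$. An ordered pair of elements of $X_\ell$, with parts $x$ and $x'$, {\em matches} $t$
for $(i,j)$ if, for each $m\leq c$, the difference of their digits in the $m$th position
belonging to $(i,j,x,x')$ is $t_m$. For $(j,i)$ we reverse the pair. A proportion $q^{-c}$ of all
pairs match $t$, and no pair matches two words unless one is a prefix of the other.

\begin{construction}\label{con}
Take a complete $k$-partite graph with at most $M$ vertices in each of its $k$ groups, and with a
word of length at most $\ell/f$ on each edge. For a vertex $v$ in group $i$, define a matrix
$V_v$ with rows and columns indexed by $X_\ell$ as follows.
\begin{itemize}
\item Choose distinct $a_1,\ldots,a_k\in\F_M$, and give the vertices $v$ within each group
distinct labels $o_v\in\F_M$. For $(\alpha,\beta)\in\F_M^2$ put
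$x_v(\alpha,\beta)=\alpha+a_i\beta+o_v$. (For one vertex from each group, these functions describe
the blocks of a transversal design.)
\item Let $T_v(\alpha,\beta)$ be the tensor product of $B_i$, of order $q'^{\,b}$, with one factor
of order $q$ for each digit. These factors are $B_i$, with the following exceptions. If $vv'$ is
an edge between groups $i<j$ with word $t_1\cdots t_c$, then for $m\leq c$, in the $m$th position
belonging to $(i,j,x_v(\alpha,\beta),x_{v'}(\alpha,\beta))$, the factor for $v'$ is $I$ and the
factor for $v$ is the permutation matrix supported on the pairs with difference $t_m$.
\item Let $H$ be a Hadamard matrix indexed by $\F_M$. The block of $V_v$ in position
$((x,y),(\alpha,\beta))$ is $M^{-1/2}H(y,\beta)T_v(\alpha,\beta)$ if $x=x_v(\alpha,\beta)$, and is
zero otherwise.
\end{itemize}
\end{construction}

\begin{lemma}\label{flat}
Each $V_v$ is real orthogonal. If $vv'$ is an edge whose word $t$ has length $c$, then
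$V_vV_{v'}^\top$ has entries $\pm\sqrt{q^c/n_\ell}$ on the pairs matching $t$, and is zero
elsewhere.
\end{lemma}

\begin{proof}
For fixed $(\alpha,\beta)$ the vertices of a group have distinct values $x_v$. So at most one edge
makes an exception in any digit position, and $T_v(\alpha,\beta)$ is well defined and orthogonal.
For each $x$ and $\beta$ there is one $\alpha$ with $x_v(\alpha,\beta)=x$. Hence $V_v$ is, up to
the order of its columns, a direct sum of copies of $M^{-1/2}H\otimes I$ multiplied by a block
diagonal orthogonal matrix.

Given $x$ and $x'$, exactly one $(\alpha,\beta)$ has $x_v=x$ and $x_{v'}=x'$. So the block of
$V_vV_{v'}^\top$ in position $((x,y),(x',y'))$ is $\pm M^{-1}T_vT_{v'}^\top$. In the $c$ positions
where the edge $vv'$ makes an exception, the factors of this product are the required permutation
matrices. In every other position at most one of the two factors is exceptional, so their product
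is flat by Lemma \ref{nets}. The modulus is determined by orthogonality.
\end{proof}

A {\em segment} is a set of points of the form $\sigma=Y_\sigma\times X_{\ell(\sigma)}$, where
$|Y_\sigma|$ is a Hadamard order. We call $\ell(\sigma)$ its {\em level}. Our points will be
partitioned into segments and a few {\em isolated} points. For $\ell\leq\ell(\sigma)$ we may
regard $\sigma$ as $(Y_\sigma\times\Z_q^{\ell(\sigma)-\ell})\times X_\ell$, by moving the last
digits to the first factor.

A {\em bundle} of level $\ell$ is a space $\phi\otimes\C^{X_\ell}$, supported on one or more
segments, where $\phi$ is a real unit vector whose modulus is constant on each segment. Its
{\em density} is $\|\phi\|_\infty^2$. This is $n_\ell/|\sigma|$ for a bundle supported on a single
segment $\sigma$. The rows of a Hadamard matrix decompose $\C^\sigma$ into $|Y_\sigma|$ orthogonal
{\em top} bundles of level $\ell(\sigma)$. In the same way, a Hadamard matrix on the last digit
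{\em splits} a bundle of level $\ell$ into $q$ bundles of level $\ell-1$.

A {\em class} is a submatrix of some $P_{ij}$ indexed by two segments $\sigma\times\tau$. The
{\em tile} of a word in a class is the set of positions matching that word. Extending the word
{\em cuts} the tile into $q$ equal tiles. A tile is {\em plain}, with {\em value} $\pm z$, if each
of its entries is $z$ or $-z$, where possibly $z=0$. It is {\em oblique} if moreover $z$ is
neither real nor purely imaginary. If we add entries $\pm z'$ to a plain tile, and
$\mathrm{Re}(\bar zz')=0$, then the loads add, whatever the signs. We then say that $z'$ is
{\em perpendicular} to $z$.

\begin{definition}
A {\em gadget} of order $g\leq M$ and level $\ell$ consists of unitary matrices $G_1,\ldots,G_k$
of order $g$, together with the following data. The rows of $G_i$ are the vertices of group $i$ in
Construction \ref{con}, and each edge has a word of length at most $\ell/f$. The vertices $v$ of
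group $i$ have mutually orthogonal bundles $\phi_v\otimes\C^{X_\ell}$ in the unused space of basis
$i$. The {\em weight} of an edge $vv'$ is the entry $(G_iG_j^*)_{vv'}$. To {\em add} the gadget,
append to each $\Phi_i$ the columns of
\[ [\,\phi_{v_1}\otimes V_{v_1}\mid\cdots\mid\phi_{v_g}\otimes V_{v_g}\,]\,(G_i\otimes I), \]
where $v_1,\ldots,v_g$ are the vertices of group $i$.
\end{definition}

Adding a gadget gives a partial system in which the bundles of the gadget have been used. An edge
$vv'$ of weight $y$ adds $y\,\phi_v\phi_{v'}^\top\otimes V_vV_{v'}^\top$ to $P_{ij}$. By Lemma
\ref{flat}, in the class $\sigma\times\tau$ this is a real multiple of $y$ times a pattern of
signs on the tile of its word, with squared Frobenius norm
\begin{equation}\label{mass}
|y|^2\,n_\ell\,\big\|\phi_v|_\sigma\big\|^2\,\big\|\phi_{v'}|_\tau\big\|^2 .
\end{equation}
Edges of weight zero are given the empty word and ignored. The essential point is that the words
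on different edges may be chosen independently.

Finally, we record a standard orthogonal design (see \cite{GeramitaSeberry}).

\begin{lemma}\label{clifford}
For each unit vector $y=(y_0,\ldots,y_K)\in\C^{K+1}$ there is a Hermitian unitary matrix
$\Gamma(y)$ of order $M$ which has, for each $m$, exactly $M/2$ entries $\pm y_m$ and $M/2$
entries $\pm\bar y_m$, and is otherwise zero. The positions and signs do not depend on $y$.
\end{lemma}

\begin{proof}
Sum the matrices
$\left(\begin{smallmatrix}1&0\\0&-1\end{smallmatrix}\right)^{\otimes m}\otimes
\left(\begin{smallmatrix}0&y_m\\ \bar y_m&0\end{smallmatrix}\right)\otimes I$. They have disjoint
supports, they anticommute, and their squares are $|y_m|^2I$.
\end{proof}

\section{Asymptotic existence of mutually unbiased bases}\label{existence}

In this section $d\to\infty$, and implied constants depend only on $k$. We first partition the
points. We then fill the rows of the isolated points (Proposition \ref{isolated}), the rows of all
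segments but one (Proposition \ref{border}), and the last segment (Proposition \ref{last}). We use
two known results on Hadamard matrices.

\begin{theorem}[\cite{Paley,Seberry}]\label{hadamard}
If $p\equiv3\bmod4$ is prime, then $p+1$ is a Hadamard order. If $m$ is a positive integer and
$2^t\geq4m^2$, then $2^tm$ is a Hadamard order.
\end{theorem}

Hence consecutive Hadamard orders near $x$ differ by $O(x^{2/3})$. By the prime number theorem for
progressions, for large $x$ the interval $[x,2x]$ contains a Hadamard order congruent to $4$
modulo $8$.

Let $G\geq k^2M(K+2)$ be a power of $q$, and put $\epsilon=1/(100GK)$ and $\iota=1/(16f)$. Since
$\log_qq'$ is irrational, we can choose $b=O(1)$ and an integer $\ell_*$ such that
\begin{equation}\label{scale}
1+\epsilon\leq d/n_{\ell_*}\leq1+2\epsilon .
\end{equation}
Put $R=\log d$ and
\[ c_1=\lceil30\log_qR\rceil,\qquad c_2=\lceil2\iota\log_qd\rceil,\qquad \ell_1=fc_1,\qquad \ell_2=fc_2 .\]
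Then $n_{\ell_1}=R^{O(1)}$ and $n_{\ell_2}=\Theta(d^{1/8})$. Choose $L$ with
$n_L=\Theta(d^{1-\iota})$. Let $n=4n_{\ell_1}$, let $u\equiv d\bmod n$ with $1\leq u\leq n$, and put
\[ r=k+4,\qquad p=u\binom r2+n(r+1),\qquad w=p+h\binom{(k-1)u}{2}, \]
where $h$ is the least power of $2$ with $h\geq p+ku$. Thus $w=R^{O(1)}$. Let $W=O(R)$ be a prime
greater than $q\ell_2+n_0$.

\begin{construction}\label{segments}
Partition the $d$ points into $u$ isolated points and the following segments.
\begin{itemize}
\item There are $2w$ {\em active} segments, arranged in $w$ pairs of {\em twins}
$\sigma,\bar\sigma$, and $2rwW$ {\em passive} segments. They all have the same level and the same
size $s=\Theta(d^{3/4})$, with $|Y_\sigma|=\Theta(d^{\iota/4})$ a power of $q$.
\item There are segments $S_1,\ldots,S_r$ of level $L$ and equal size $\Theta(d/R^2)$, with
$|Y_{S_t}|$ a power of $q$.
\item There is a segment $S_0$ of level $L$. By Theorem \ref{hadamard} we can choose it so that
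the number $D$ of points remaining satisfies $n_L\leq D=O(d^{1-\iota/3})$. Note that $n$ divides $D$.
\item The remaining points form {\em residual} segments. Let $A$ be the least power of $q$ with
$A\geq R^{10}$, and let $A'\in[A,2A]$ be a Hadamard order with $A'\equiv4\bmod8$. Write
$D/n_{\ell_1}=A'x+Ay$ with integers $0\leq x<A$ and $y\geq0$. Each term $2^t$ in the binary
expansion of $x$ gives a segment of level $\ell_1$ with $|Y_\sigma|=2^tA'$. Each term $q^t$ in the
base $q$ expansion of $y$, counted with multiplicity, gives a segment of size $Aq^tn_{\ell_1}$ and
level $\min(\ell_1+t,L)$.
\end{itemize}
The segments $S_0,\ldots,S_r$ are {\em large} and the others are {\em small}. The {\em zone} $Z_0$
consists of $S_0$ and the residual segments. For $1\leq t\leq r$, the zone $Z_t$ consists of $S_t$
and $2wW$ passive segments, the zones being disjoint.
\end{construction}

There are $O(R)$ residual segments, each with $|Y_\sigma|\geq R^{10}$, and those of level less
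than $L$ have $O(R^{20})$ top bundles in total. The small segments together have
$O(d^{1-\iota/3})$ points and $O(d^{2\iota/3})$ top bundles. We adopt three conventions.

\medskip\noindent\emph{Taking bundles.} To take a bundle of level $\ell$ from a segment in some
basis, choose an unused bundle of least level at least $\ell$ and split it as needed. Then fewer
than $q$ unused bundles remain at each level below the top, so that together they have smaller
dimension than a top bundle.

\medskip\noindent\emph{Auxiliary edges.} An edge whose word we do not prescribe is
{\em auxiliary}. Let $\bar c=c_1$ if its gadget has level less than $\ell_2$, and $\bar c=c_2$
otherwise. Its word is given the greatest length $c\leq\bar c$ for which the edge by itself
produces loads at most $1/2$. Its {\em cost} is $q^{-c}$. If one end is supported on a set $S$,
with $|\phi|$ constant there, and the other end has density $\delta$, then the empty word would
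give loads at most $\delta d/|S|$. This quantity will always be $o(1)$, so $c$ exists and
\begin{equation}\label{cost}
q^{-c}\leq q^{-\bar c}+2q\,\delta d/|S| .
\end{equation}
For each pair of bases we choose the auxiliary words so that none is a prefix of another. This can
be done as they are requested, by the rule used for bundles, as long as the total cost is at most
$1$. We will see that it is $o(1)$. Thus auxiliary edges have disjoint tiles, which we call
{\em auxiliary tiles}.

\medskip\noindent\emph{Discarding and spreading.} To {\em discard} a bundle into a large segment
$S$, add a gadget of order $1$, with all $G_i=(1)$, which uses this bundle and a bundle from $S$
in every other basis. All its edges are auxiliary. To {\em spread} a bundle of level $\ell$ over a
set $\T$ of segments, with prescribed norms $\|\phi|_\tau\|$, take a bundle of level $\ell'$ from
each $\tau\in\T$. Here $\ell'=\ell$ if $\T$ contains a residual segment, and
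$\ell'=\max(\ell,\ell_2)$ otherwise. Combine these bundles by a real orthogonal matrix whose first
row is the list of norms. Split the first combination until a bundle of level $\ell$ appears, and
discard the other $|\T|+O(R)$ pieces. Every piece has density at most
$n_{\ell'}/\min_{\tau\in\T}|\tau|$.

\medskip
An isolated point has a non-zero inner product with every point of the other bases, and this
threatens to disturb every class. We avoid that by placing the compensating vectors on the active
segments. The device was suggested by the Tremain frames of \cite{Tremain}.

\begin{proposition}\label{isolated}
There is a partial system with the following properties.
\begin{enumerate}
\item[(a)] All rows and columns of the $P_{ij}$ indexed by isolated points are full. Each unused
space is a sum of bundles supported on single segments. These have level at least $\ell_1$, and at
least $\ell_2$ in active and passive segments.
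\item[(b)] Every class is either zero outside its auxiliary tiles, or is {\em covered}, meaning
that it meets no auxiliary edge and is a single plain tile of load $O(d^{-1/4})$.
\item[(c)] Each pair of twins is {\em attached} to at most two of $Z_1,\ldots,Z_r$. A covered class
involving a large segment $S_t$ has an active segment on its other side, which is attached to
$Z_t$ if $t\geq1$. No auxiliary edge meets an active segment.
\item[(d)] Entries of classes are real, except between two active segments. The classes
$\sigma\times\tau$ and $\bar\sigma\times\bar\tau$ between active segments have conjugate values.
\item[(e)] There are $R^{O(1)}$ auxiliary edges, of which $O(R)$ have level less than $\ell_2$.
The bundles taken or formed by spreading have total density $O(R^{-9})$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\delta_1,\ldots,\delta_u$ be the unit vectors at the isolated points. For the $m$th pair of
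twins put
\[ e_m=(\one_\sigma+\one_{\bar\sigma})/\sqrt{2s},\qquad e'_m=\ii(\one_\sigma-\one_{\bar\sigma})/\sqrt{2s}. \]
These $u+2w$ vectors are orthonormal. Let $\mathcal C$ be their real span. Put $\mu=d^{-1/2}$,
$\xi=2s/d$ and $\omega_t=|Z_t|/d$. Write $\omega=\omega_1=\cdots=\omega_r=o(1)$ and
$\eta=1-\omega_0-r\omega=u\mu^2+w\xi$. Note that $xe_m+x'e'_m$ has entries of modulus $\mu$ on its
two segments exactly when $x^2+x'^2=\xi$.

\begin{enumerate}
\item We define orthonormal vectors $z_{t,a}\in\mathcal C$ for $0\leq t\leq r$ and $1\leq a\leq n$,
using each of $e_1,\ldots,e_p$ for just one value of $a$. For $a>u$ the $z_{t,a}$ are $r+1$ of the
$e_m$. For each $a\leq u$ we use $\binom r2+r+1$ of the $e_m$, renamed $e_{tt'}$
($1\leq t<t'\leq r$) and $e_{(t)}$ ($0\leq t\leq r$). With $e_{t't}=-e_{tt'}$, put
\begin{align*}
z_{t,a}&=\sqrt\omega\Big(\delta_a+\sum_{t'\neq0,t}e_{tt'}\Big)+\sqrt{1-r\omega}\;e_{(t)}\qquad(t\geq1),\\
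z_{0,a}&=\sqrt{\omega_0}\,\delta_a+\frac1{\sqrt{1-r\omega}}\Big(\sqrt\eta\,e_{(0)}-\sqrt{\omega\omega_0}\sum_{t\geq1}e_{(t)}\Big).
\end{align*}
Orthonormality is a direct check. For $t\geq1$, a pair of twins is attached to $Z_t$ if its vector
$e_m$ occurs in some $z_{t,a}$. Let $F$ be the orthogonal complement of the $z_{t,a}$ in
$\mathcal C$. The projections of the $\delta_a$ onto $F$ are orthogonal, with squared norm $\eta$.

\item Next we find flat vectors in $F$. Let $g_0$ have coordinate $\mu$ on each $\delta_a$,
\[ -\mu\sqrt{\omega/(1-r\omega)}\ \text{ on each } e_{(t)}\ (t\geq1),\qquad
-\mu\sqrt{\omega_0/(\eta(1-r\omega))}\ \text{ on each } e_{(0)}, \]
and zero on the other $e_m$. The squares of these coordinates are at most $2\mu^2/\xi<\xi$. For
$m\leq p$ choose its coordinate on $e'_m$ so that the two coordinates of the $m$th pair have sum
of squares $\xi$, and for $m>p$ let it be zero. Then $g_0\in F$ and
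$\|g_0\|^2=u\mu^2+p\xi\leq h\xi$.

Divide the remaining pairs of twins into sets of size $h$, one for each $x<y$ in
$\{1,\ldots,(k-1)u\}$, and let $H$ be a Hadamard matrix of order $h$. Obtain
$g_1,\ldots,g_{(k-1)u}$ from $g_0$ as follows. On the set belonging to $x<y$, add
$\sqrt\xi\sum_mH(x,m)(\cos\theta\,e_m+\sin\theta\,e'_m)$ to $g_y$, and add
$\sqrt\xi\sum_mH(x',m)e_m$ to $g_{x'}$ for each $x'\neq y$. These vectors lie in $F$, have squared
norm $\eta$, and have modulus $\mu$ at all isolated and active points. Also
$\langle g_x,g_y\rangle=\|g_0\|^2+h\xi\cos\theta$, which can be made $0$ or $\mu$, independently
for each pair.

So for each $j$ we obtain vectors $g^j_{i,a}\in F$, for $1\leq i\leq k$ and $1\leq a\leq u$, by
taking the projection of $\delta_a$ when $i=j$ and the vectors $g_x$ when $i\neq j$. We choose the
angles so that distinct vectors have inner product $0$ if they have the same index $i$, and $\mu$
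otherwise. Their Gram matrix does not depend on $j$. Hence there are orthogonal maps
$\Psi_j\colon\R^{\dim F}\to F$ such that $\Psi_j\Psi_i^*\delta_a=g^j_{i,a}$ for all $i$, $j$ and
$a$. We begin with $\Phi_j=\Psi_j$. Then the entries between an isolated point and an isolated or
active point have load $1$. Each class between active segments is constant, with load at most
$d/s^2$, and twin classes are conjugate.

\item This step, with the next, makes the unused space a sum of bundles. For each active segment
$\sigma$ choose distinct zones $Z_{t_1},\ldots,Z_{t_k}$, with $t_l\geq1$, to which it is not
attached. Choose passive segments $\sigma_{l,y}\subset Z_{t_l}$ for $y\in\Z_W\setminus\{0\}$, no
segment being chosen twice, and put $\sigma_{l,0}=\sigma$. In basis $l$ take from $\sigma_{l,y}$
the bundle of level $\ell_2$ with constant $\phi$. By repeatedly splitting the constant piece, and
finally using a Hadamard matrix of order $n_0$, decompose it into $(q-1)\ell_2$ bundles and $n_0$
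real flat vectors. Number these pieces $\nu=0,1,\ldots$ in the same way in all segments, with
piece $0$ the constant vector. There are fewer than $W$ pieces.

For each $(\nu,y)\neq(0,0)$, join the pieces numbered $\nu$ in the segments $\sigma_{l,y+l\nu}$,
$1\leq l\leq k$. For bundles this means adding a gadget of order $1$ with all $G_l=(1)$ and empty
words. For vectors it means appending one unit column to each $\Phi_l$. The two segments of a
class determine $(\nu,y)$, so no class is used twice, and $\sigma\times\sigma$ is not used. The
classes used are covered, with real entries of load $O(dn_{\ell_2}/s^2)$. Each of them joins
passive segments in different zones, or an active segment to a passive segment in a zone to which
it is not attached.

\item It remains to use the $z_{t,a}$. For each $i$ and $t$, divide the vectors $z_{t,a}$ into four
matrices $U$ with $n_{\ell_1}$ columns. Each row of $U$ has at most one non-zero entry, which is
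real, and the four matrices have disjoint sets of non-zero rows. For each $U$ apply Construction
\ref{con} at level $\ell_1$, with one vertex $l$ in each group $l$. The edges at $i$ have the empty
word, and the others are auxiliary. Append $UV_i$ to $\Phi_i$. For $l\neq i$ append
$\phi_l\otimes V_l$ to $\Phi_l$, where $\phi_l$ is spread over $Z_t$ with constant modulus. The
pieces left by spreading are discarded into $S_0$.

This adds $\phi_l^\top\otimes UV_iV_l^\top$ to $P_{il}$. Since $V_iV_l^\top$ is flat, a row in
which $U$ has the entry $x$ acquires real entries of modulus $|x|/\sqrt{|Z_t|}$ on $Z_t$. At an
isolated point $x=\sqrt{\omega_t}$, so the load is $1$. On an active segment $x$ is constant, with
$x^2\leq1/s$, so we obtain covered classes of load $O(R^2/s)$. These were not used in step 3. The
auxiliary edges meet only classes within a zone, or between a zone and $S_0$, and none of those
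is covered.
\end{enumerate}

Properties (a)--(d) now hold. Spreading over $Z_0$ produces $O(R)$ bundles of density at most
$R^{-10}$. The other $R^{O(1)}$ bundles have density $O(n_{\ell_2}/s)$. This gives (e).
\end{proof}

The next two lemmas fill tiles, at the expense of creating auxiliary edges which have an end in a
large segment.

\begin{lemma}\label{pair}
Suppose that the tiles of a word of length $c$ in the classes $\sigma\times\tau$ of $P_{ij}$, for
$\tau\in\T$, are plain with loads less than $1$, and that their values are real multiples of one
complex number. Let $\Delta$ be their total deficit, and suppose that $\ell\geq fc$ and
$n_\ell\geq\Delta$. Then they can be made full by a gadget of order $2$ and level $\ell$ which has
one bundle in $\sigma$, one spread over $\T$, and the rest in any chosen large segment $S$. All
its other edges are auxiliary, and those not at the spread bundle have real weights.
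\end{lemma}

\begin{proof}
Put $\zeta=\sqrt{\Delta/n_\ell}$. Take $G_l=I$ for $l\neq j$, and
\[ G_j=\begin{pmatrix}\bar\theta\zeta&\bar\theta\sqrt{1-\zeta^2}\\-\sqrt{1-\zeta^2}&\zeta\end{pmatrix},\]
where $|\theta|=1$ and $\theta$ is perpendicular to the given values. The first vertex of group
$i$ has a bundle in $\sigma$. The first vertex of group $j$ has a bundle spread over $\T$, with
$\|\phi|_\tau\|^2$ proportional to the deficit of the tile in $\sigma\times\tau$. The edge between
them has weight $\theta\zeta$, and we give it the given word. Now apply \eqref{mass}.
\end{proof}

When using Lemma \ref{pair} we first cut the tiles, if necessary, until $\Delta\leq n_L$. We take
the least admissible $\ell\geq\ell_1$ if $\sigma$ is residual, and the least admissible
$\ell\geq\ell_2$ otherwise. Pieces left by spreading are discarded into $S$.

The following proof distributes deficits by laying them end to end, as in the spectral tetris
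construction of tight frames \cite{tetris}.

\begin{lemma}\label{row}
Fix a basis $i$ and a segment $\sigma\neq S_0$. Suppose that some large segments are designated
{\em soft}, with total size $\gamma d$ where $\gamma=\Omega(R^{-2})$, and at most three others are
designated {\em solid}. Suppose that $o(\gamma d)$ points lie in neither kind of segment, and that
the following hold in the rows $\sigma$ of every $P_{ij}$.
\begin{enumerate}
\item[(a)] All positions outside the soft and solid segments are full.
\item[(b)] Each solid class is a single real plain tile of load $o(\gamma)$. If there is a solid
segment, then $|Y_\sigma|$ is a power of $q$.
\item[(c)] The soft classes are zero outside $o(|Y_\sigma|/R)$ auxiliary tiles of total cost
$o(1)$. Each of these tiles is full, or is plain with load at most $1/2$ and not oblique.
\end{enumerate}
If the unused space in $\sigma$ consists of $m=(1-o(\gamma))|Y_\sigma|$ top bundles, then all these
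rows can be made full by $m$ gadgets of order $16q+6$ and level $\ell(\sigma)$. Each uses one top
bundle of $\sigma$, and otherwise only bundles in soft or solid segments or in $S_0$. Their
auxiliary edges do not meet the bundles of $\sigma$, and have real or purely imaginary weights.
\end{lemma}

\begin{proof}
Fix $j\neq i$, and measure deficits in units of $n_{\ell(\sigma)}$. By Lemma \ref{conservation} the
total deficit is $m$. We share it out so that each top bundle receives $1$.

Cut each solid class into $|Y_\sigma|$ tiles and give one to each top bundle. This gives each
bundle $1-\gamma+o(\gamma)$, and leaves $o(\gamma|Y_\sigma|)$ tiles. Cut the soft classes into
tiles whose deficits, if they were zero tiles, would lie in $(\gamma/8q,\gamma/8]$. Call such a
tile {\em blank} if it meets no auxiliary tile. Words have length $O(R)$. So by (c) the positions
which are not yet assigned, not full and not in blank tiles can be cut into $o(m)$ plain tiles,
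each of deficit at most $\gamma/8$. Give these to distinct bundles.

Every bundle now lacks an amount between $\gamma/2$ and $2\gamma$. Lay the deficits of the blank
tiles end to end, and divide the resulting interval among the bundles in order. Each bundle meets
at most $16q+2$ blank tiles, and each blank tile is shared by at most two bundles. Give every share
a phase $1$ or $\ii$, perpendicular to the value of its tile, in such a way that two shares of the
same blank tile have different phases.

Do this for every $j$. For each top bundle form a gadget with $G_i=I$, using this bundle at the
first vertex of group $i$. Its at most $16q+6$ shares in $P_{ij}$ have sum $1$. So we can choose
$G_j$ to be a real orthogonal matrix, with some rows multiplied by $-\ii$, such that the first row
of $G_j^*$ lists the square roots of the shares with their phases, followed by zeros. The vertex
corresponding to a share has a bundle in the large segment of that share, and its edge to the top
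bundle has the word of that share. All other bundles are in $S_0$, and all other edges are
auxiliary. The prescribed words have length at most $c_1$ if $\ell(\sigma)<\ell_2$, and at most
$c_2$ otherwise, so they are admissible. By \eqref{mass} all the tiles become full.
\end{proof}

Call two disjoint plain tiles of the same $P_{ij}$ {\em conjugate} if their words have equal
lengths, their classes have equal dimensions, and their values are complex conjugates.

\begin{proposition}\label{border}
There is a partial system whose unused spaces are supported on $S_0$, and in which all positions
outside the classes $S_0\times S_0$ are full. These classes are zero outside $O(d^\iota/R^2)$ plain
auxiliary tiles, of total cost $o(1)$ and load at most $1/2$. The oblique tiles among them fall
into conjugate pairs.
\end{proposition}

\begin{proof}
Begin with Proposition \ref{isolated}, in which the oblique tiles fall into conjugate pairs. We
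will fill oblique tiles only by Lemma \ref{pair}, and always fill a conjugate pair by gadgets with
conjugate matrices and the same large segment. The new oblique tiles then also fall into conjugate
pairs.

\begin{enumerate}
\item We fill the classes between small segments. Each is a union of $O(R)$ plain tiles, to which
we apply Lemma \ref{pair}. Normally $\T$ is a single segment. But for a residual segment $\sigma$
we treat all passive segments together, and we treat together all active segments attached to the
same zones. (The classes concerned are real and plain, so the empty word serves.) We always take
$S=S_t$, where $t\geq1$ and no active segment involved is attached to $Z_t$. This is possible
since $r>4$.

The new oblique tiles lie between an active segment and some $S_t$. Fill these by Lemma
\ref{pair}, with $\sigma$ the active segment, $\T=\{S_t\}$ and $S=S_t$. All remaining oblique tiles
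now lie in classes $S_t\times S_t$. Finally, discard every unused bundle of a small segment which
is not a top bundle, again into some $S_t$ to whose zone the segment is not attached.

Before cutting, $O(R^3)$ applications involve residual segments. Each uses bundles of total
density $O(R^{-10}+d^{-\iota/3})$ in those segments. There are $R^{O(1)}$ bundles used by Lemma
\ref{pair} in active and passive segments, each of density at most $R^{O(1)}d^{-\iota/3}$. Indeed
the first applications have $\Delta\leq R^{O(1)}sd^{-\iota/3}$. The oblique tiles arise from
gadgets with $n_\ell=O(d^{1/2})$, so they have cost $O(d^{-2\iota})$ by \eqref{cost}, and the same
bound on $\Delta$ holds for them. In particular no level requested exceeds that of its segment.
The final discards have total density at most $1/|Y_\sigma|$ in each $\sigma$. So all bundles used
so far have total density $O(R^{-7})$. There are $O(R^3)$ auxiliary edges of level less than
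$\ell_2$, and $O(d^{2\iota/3})$ others. By \eqref{cost} their total cost is $O(R^{-5})$.

\item Apply Lemma \ref{row} to every small segment in every basis. For an active segment, $S_0$
and the $S_t$ in the zones to which it is attached are solid, and the other large segments are
soft. For any other small segment all large segments are soft. A residual segment meets
$O(R^2+|Y_\sigma|d^{-\iota/3})$ auxiliary edges, and an active or passive segment meets $R^{O(1)}$.
So the hypotheses hold by step 1.

This adds $O(d^{2\iota/3})$ auxiliary edges, of which $O(R^{20})$ have level less than $\ell_2$.
They join bundles in large segments, of total dimension $O(d^{1-\iota/3})$. Their cost is
$O(R^{-10})$ by \eqref{cost}. All rows and columns of small segments are now full.

\item Fill the classes $S_t\times S_{t'}$ with $t,t'\geq1$ by Lemma \ref{pair}, with $S=S_0$. These
classes consist of $O(Rd^{2\iota/3})$ plain tiles, with total deficit $O(d/R^4)$. So we add
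$O(d^\iota/R^4)$ gadgets, whose bundles have total density $O(R^{-2})$. Every new auxiliary edge
has an end in $S_0$, so their total cost is $O(R^{-2})$.

The remaining oblique tiles lie between some $S_t$ and $S_0$, and have total deficit $O(d/R^4)$.
Fill them by Lemma \ref{pair}, with $\sigma=S_t$, $\T=\{S_0\}$ and $S=S_0$. The same estimates
apply, and all remaining oblique tiles now lie in $S_0\times S_0$. Discard into $S_0$ the $O(R)$
unused bundles of $S_1,\ldots,S_r$ which are not top bundles.

\item Apply Lemma \ref{row} to $S_1,\ldots,S_r$ in every basis, with $S_0$ soft and no solid
segments. Here $\gamma=1-o(1)$ and $|Y_{S_t}|=\Theta(d^\iota/R^2)$, so the hypotheses hold. This
adds $O(d^\iota/R^2)$ auxiliary edges in $S_0\times S_0$, of total cost $O(R^{-2})$.
\end{enumerate}

No auxiliary edge was placed in a covered class or in a class already filled. The total cost is
$o(1)$, and only a proportion $o(1)$ of each segment is used before Lemma \ref{row} is applied to
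it. The same is true of $S_0$ throughout. So all the words and bundles requested were available.
\end{proof}

In the last segment there is nowhere to put further auxiliary edges. Instead we use triples of
gadgets whose unwanted edges complete one another.

\begin{proposition}\label{last}
The partial system of Proposition \ref{border} extends to one in which the $\Phi_i$ are square and
every $P_{ij}$ is full.
\end{proposition}

\begin{proof}
The unused spaces have equal dimensions. So, by our rule for taking bundles, they have the same
number of bundles at each level. Use up those below level $L$, and $O(1)$ top bundles, in gadgets
of order $1$ with real auxiliary edges. We may then assume that each unused space is a sum of top
bundles, of dimension $Qn_{L-2}$, where
\[ Q=T\binom k2M(K+2) \]
for an integer $T=\Theta(d^\iota)$. We measure deficits in units of $n_{L-2}$.

Put $c=\ell_*-L+2$. On a word of length $c$, an edge of weight $y$ produces load $\lambda|y|^2$ if
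it has level $L-2$, and $K\lambda|y|^2$ if it has level $L$, where
$\lambda=dn_{\ell_*}/|S_0|^2$. By \eqref{scale} we have $1-2\epsilon\leq\lambda\leq1$, and
$q^c=(\lambda+o(1))Q$.

For each pair $i<j$ we add $T$ {\em triples}. A triple depends on a unit vector
$y=(0,y_1,\ldots,y_K)$, to be chosen later. Define $y'$ by taking $y'_m$ perpendicular to $y_m$ for
$1\leq m\leq K$, and $y'_0>0$, with
\begin{equation}\label{complement}
\lambda|y_m|^2+K\lambda|y'_m|^2=1,\qquad K\lambda\,(y'_0)^2=\lambda':=\lambda-K(1-\lambda).
\end{equation}
Summing these equations shows that $y'$ is a unit vector. The triple consists of three gadgets of
order $M$, in which all matrices not mentioned are $I$:
\[ G_i=\Gamma(y)\ \text{ at level }L-2;\qquad G_j=\Gamma(y)\ \text{ at level }L-2;\qquad
G_i=G_j=\Gamma(y')\ \text{ at level }L. \]
The triples exhaust the unused spaces. For the pair $\{i,j\}$ itself, the three matrices of
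weights are $\Gamma(y)$, $\Gamma(y)$ and $I$. We call the edges of these two copies of $\Gamma(y)$
{\em free}. For a pair having one element in common with $\{i,j\}$, the first two matrices are
$\Gamma(y)$ and $I$ in some order, and the third is $\Gamma(y')$. For any other pair all three are
$I$.

Fix a pair of bases. We first place the edges which are not free, in four kinds of tile.
Corresponding entries of $\Gamma(y)$ and $\Gamma(y')$ with $m\geq1$ share a word of length $c$,
whose tile is full by \eqref{complement}. An entry $\pm y'_0$ has its own word of length $c$, with
load $\lambda'$. An entry of $I$ has its own word, of length $c$ at level $L-2$ and of length $c-2$
at level $L$, with load $\lambda$. None of these loads depends on $y$. Together the tiles occupy
the area of
\[ Q-2MT=\Big(1-\frac4{k(k-1)(K+2)}\Big)Q \]
words of length $c$, which is less than $(1-3\epsilon)Q$.

Call the tile of a word of length $c-\log_qG$ a {\em cell}. There are $q^c/G\leq(1+o(1))T/2$ cells,
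and $o(T)$ of them meet auxiliary tiles. So we can pack our tiles into the other cells, with only
one kind in each cell and at most four cells partly occupied. A completely occupied cell is either
full, or is a real plain tile with deficit at most $4G(K+1)\epsilon\leq M/4$.

We now divide the positions which are not full into {\em items}, an item being a conjugate pair of
tiles. Pair off the completely occupied cells of each kind which is not full. Cut the zero cells
into {\em blank} items with deficits in $(M/2q,M/2]$. What remains lies in $o(T)$ cells. Since there
are $O(d^\iota/R^2)$ auxiliary words, each of length $O(R)$, it can be cut into $o(T)$ plain tiles
of deficit at most $M/4$. We cut conjugate oblique tiles in the same way, so that they still pair
off. Any other plain tile, cut once more, gives $q/2$ items. So there are fewer than $T$ items
which are not blank, and every item has deficit at most $M/2$.

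When all triples have been added, $P_{ij}$ is unitary and has squared Frobenius norm $d$. The free
edges contribute $2MT$ units of this, so the total deficit of the items is $2MT$. Give the items
which are not blank to distinct triples of the pair $\{i,j\}$. Lay the blank items end to end, and
divide them so that each triple receives $2M$ in all. Each triple has at most $4q+3\leq K$ shares,
and each blank item is shared by at most two triples.

For the $m$th share of a triple, let $2M|y_m|^2$ be the size of the share, and let any remaining
$y_m$ be zero. Then $y$ is a unit vector. Choose $y_m$ perpendicular to the value of the first tile
of the item, so that $\bar y_m$ is perpendicular to the value of the second. For a shared blank
item make one share real and the other purely imaginary. By Lemma \ref{clifford} the triple has
$M$ free edges of weight $\pm y_m$ and $M$ of weight $\pm\bar y_m$. Cut each tile of the item into
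$M$ tiles, and place the former edges on the first tile and the latter on the second. By
\eqref{mass} every item becomes full. All the words used have length at most $c_2+O(1)\leq(L-2)/f$.
The vectors $y$ chosen for one pair of bases do not affect the loads for any other pair, so all
pairs can be filled simultaneously.
\end{proof}

\begin{theorem}\label{main}
For every integer $k$ there is a constant $C_k$ such that $\C^d$ has $k$ mutually unbiased bases
for all $d>C_k$. That is, $N(d)\to\infty$ as $d\to\infty$.
\end{theorem}

\begin{proof}
We may assume that $k\geq2$. Construction \ref{segments} applies to every sufficiently large $d$.
Propositions \ref{isolated}, \ref{border} and \ref{last} give unitary matrices
$\Phi_1,\ldots,\Phi_k$ of order $d$ such that, for $i\neq j$, every entry of $\Phi_i\Phi_j^*$ has
modulus $d^{-1/2}$. Their rows are the required bases.
\end{proof}

\section{Generalisations and modifications}

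We close with two other forms of Theorem \ref{main}, and with the limits of the method.

\subsection{Unbiased Hadamard matrices and incoherent frames}

Apply Theorem \ref{main} with $k+1$ bases, and put $H_i=\sqrt d\,\Phi_i\Phi_{k+1}^*$. Then in every
sufficiently large order there are complex Hadamard matrices $H_1,\ldots,H_k$ such that
$d^{-1/2}H_iH_j^*$ is also a complex Hadamard matrix for all $i\neq j$.

Placing $k$ MUBs side by side gives a $d\times kd$ tight frame with coherence $d^{-1/2}$. No union
of two or more orthonormal bases has smaller coherence, because every unit vector has a coordinate
of modulus at least $d^{-1/2}$ in each basis. So for fixed $k\geq2$, the least coherence of a union
of $k$ orthonormal bases of $\C^d$ is exactly $d^{-1/2}$ for all large $d$.

\subsection{Orthogonal Cartan subalgebras}

The traceless matrices which are diagonal in a given orthonormal basis form a Cartan subalgebra of
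$\mathfrak{sl}_d(\C)$. Two such subalgebras are orthogonal for the Killing form precisely when the
bases are unbiased \cite{BSTW}. Theorem \ref{main} therefore gives the following.

\begin{proposition}
For every $k$ and all sufficiently large $d$, the Lie algebra $\mathfrak{sl}_d(\C)$ has $k$
pairwise orthogonal Cartan subalgebras, each closed under the conjugate transpose. \qed
\end{proposition}

\subsection{Limits of the construction}

Theorem \ref{main} has no real analogue, since two unbiased bases of $\R^d$ give a real Hadamard
matrix, and hence $4\mid d$ when $d>2$. The proof needs the complex numbers in order to add
perpendicular terms.

The constant $C_k$ is effective but enormous, since already $M$ is doubly exponential in $k$. Our
argument says nothing about small dimensions such as $6$. The theorem of Chowla, Erd\H{o}s and
Straus gives a power of the order as a lower bound for Latin squares, and we do not know whether
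$N(d)\geq d^{\,c}$ for some constant $c>0$ and all $d$.

\end{document}
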